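\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfj}{\mathfrak{j}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

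\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Endoscopic lifting of supercuspidal representations]{Endoscopic lifting of supercuspidal representations of unramified $\U_{N}$ to $\GL_{N}$ in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We descend twisted characters of compact open subgroups from $\GL_{N}$ to unramified unitary groups over a $p$-adic field.
Using the endoscopic character relation, we deduce that every irreducible supercuspidal representation of such a unitary group is compactly induced from an explicit type, and we read off from the type its endoscopic lift to $\GL_{N}$ and its position in its $L$-packet.
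The case $p=2$ and the non-quasi-split groups are included.
\end{abstract}

\maketitle

\section{Introduction}
Our aim is to make the local Langlands correspondence explicit for all supercuspidal representations of unramified unitary groups, with no condition on the residual characteristic.

Let $E/F$ be an unramified quadratic extension of $p$-adic fields.
There are two hermitian spaces of dimension $N$ over $E$: the space $V^{+}$, which contains a self-dual lattice and defines the quasi-split group $\U_{N}$, and the space $V^{-}$.
By \cite{Mok} and \cite{KMSW}, the tempered representations of $\U(V^{+})$ and $\U(V^{-})$ fall into $L$-packets.
These are indexed by the $N$-dimensional tempered conjugate self-dual representations $\phi$ of $W_{E}\times\SL_{2}(\C)$ of parity $(-1)^{N-1}$, and a member $\pi$ of a packet is labelled by a character $\lan\,\cdot\,,\pi\ran$ of the component group of $\phi$.
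The representation $\Pi_{\phi}$ of $\GL_{N}(E)$ with parameter $\phi$ is the \textit{endoscopic lift} of $\pi$ for the standard base change embedding $\xi_{+1}$.
The lift for the other embedding $\xi_{-1}$ is its unramified quadratic twist.

These objects are defined by character identities, so computing them for a given $\pi$ is a separate problem.
Oi \cite{Oi} solved it when $\pi$ is simple supercuspidal, the group is quasi-split, and $p\neq2$.
We remove all three restrictions.
For $p=2$ there is a preliminary obstacle: the construction of all supercuspidal representations of classical groups, due to Stevens \cite{St08}, requires $p$ to be odd.
Our proof produces the representations and their parameters together.

To state the result, let $\mathcal{S}$ be the set of inertial classes of supercuspidal representations of the groups $\GL_{n}(E)$, $n\geq1$, which are stable under conjugate duality.
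For $\mfs\in\mathcal{S}$ we write $n(\mfs)$ for the corresponding $n$.
The class $\mfs$ has exactly two conjugate self-dual members $\rho_{\mfs}^{+1}$ and $\rho_{\mfs}^{-1}$, of parities $+1$ and $-1$.
Let $\SC(N)$ be the set of pairs $X=(a_{0},a_{1})$ of functions $\mathcal{S}\to\Z_{\geq0}$ such that
\[
\sum_{\mfs\in\mathcal{S}}n(\mfs)\Bigl(\frac{a_{0}(\mfs)(a_{0}(\mfs)+1)}{2}+\frac{a_{1}(\mfs)(a_{1}(\mfs)+1)}{2}\Bigr)=N.
\]
For $\nu\in\{0,1\}$ let $\mu_{\nu}(\mfs)$ be the staircase partition with rows $\mu_{\nu,j}(\mfs)=\max\{a_{\nu}(\mfs)+1-j,0\}$, $j\geq1$.
We put $b_{j}(\mfs)=\mu_{0,j}(\mfs)+\mu_{1,j}(\mfs)$.
If $b=b_{j}(\mfs)$ is positive, we let $\phi_{\mfs,j}$ be the parameter of the generalized Steinberg representation $\St\bigl(\rho_{\mfs}^{(-1)^{N-b}},b\bigr)$, and we put
\[
\phi_{X}:=\bigoplus_{\mfs,j}\phi_{\mfs,j}.
\]
We write $\phi_{X}=\phi_{\mfs,j}\oplus\phi'_{\mfs,j}$, and denote by $z_{\mfs,j}$ the element $(-1,1)$ of the component group.

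On the other hand, in Section \ref{sec:U} we attach to $X$ a hermitian space $V_{X}$, with involution $\sigma$ of $\GL(V_{X})$, and a $\sigma$-stable irreducible representation $\tilde{\lambda}_{X}$ of a compact open subgroup $J\subset\GL(V_{X})$.
It is built from a semisimple character and a representation of a finite reductive group.
We show that
\[
\tr\lambda_{X}(u)=\pm\tr\bigl(\tilde{\lambda}_{X}(\delta)A\bigr),\qquad \delta\in\mcO_{E}[u]^{\times},\quad\delta\sigma(\delta)=u,
\]
defines an irreducible representation $\lambda_{X}$ of $J^{\sigma}=J\cap\U(V_{X})$, where $A$ is an involution intertwining $\tilde{\lambda}_{X}$ with $\tilde{\lambda}_{X}\circ\sigma$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p$ be any prime.
\begin{enumerate}
\item
The representation $\pi_{X}:=\cInd_{J^{\sigma}}^{\U(V_{X})}\lambda_{X}$ is irreducible.
The map $X\mapsto\pi_{X}$ is a bijection from $\SC(N)$ onto the disjoint union of the supercuspidal duals of $\U(V^{+})$ and $\U(V^{-})$.
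\item
The $L$-parameter of $\pi_{X}$ is $\phi_{X}$.
\item
For the unramified Whittaker datum, and with $\Art$ denoting the Artin conductor, we have
\[
\lan z_{\mfs,j},\pi_{X}\ran=(-1)^{\mu_{1,j}(\mfs)+\Art(\phi_{\mfs,j}\otimes\phi_{\mfs,j}'^{\vee})}.
\]
\end{enumerate}
\end{thm}

We also tell $\rho_{\mfs}^{+1}$ from $\rho_{\mfs}^{-1}$ by their types (Proposition \ref{prop:parity}), so no unramified twist is left undetermined.
The conductors in (3) are computed from types in \cite{BHK}.

We now outline the proof.
For odd $p$, semisimple characters of a classical group are obtained from those of $\GL_{N}$ by restriction, which loses information when $p=2$.
We use Shintani descent instead.
The groups occurring in the theory of types for $\GL_{N}$, and their intersections, are groups of units of algebras, and for such groups the descent is elementary.
It is an isometry and commutes with restriction, so intertwining in $\U(V)$ can be computed in $\GL(V)$.
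The descent of a twisted character is a priori only a class function; the endoscopic character relation shows that it is a character in the cases we need.
This gives pairwise inequivalent irreducible representations $\pi_{X}$.

The same relation shows that the lift of $\pi_{X}$ contains $\tilde{\lambda}_{X}$.
This bounds its Jordan blocks by those of $\phi_{X}$ in the dominance order.
A theorem of M{\oe}glin bounds the number of supercuspidal representations with given Jordan blocks, and by counting we find that both bounds are equalities.
This proves (1) and (2) at once.
For (3), we twist one Jordan block by the unramified quadratic character and follow the action of $\sigma$ on the $\tilde{\lambda}_{X}$-isotypic part.

We next comment on related works.
For odd $p$, part (1) is a form of the results of \cite{St08} and \cite{KSS}.
For $p=2$ and general $N$, to our knowledge even compact induction was not known; tame constructions in this case are given in \cite{FS} and \cite{Tak}, and simple supercuspidal representations of dyadic symplectic groups are treated in \cite{HO}.
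The closest results to (2) assume $p$ odd.
They concern very cuspidal and epipelagic representations (\cite{Tam1,Tam2}), toral representations (\cite{Oi26}), depth zero (\cite{LS}), ramified unitary groups (\cite{BT}), and symplectic groups up to unramified twists (\cite{BHS}).
The shape of $\phi_{X}$ is the one suggested by \cite{LS} and \cite{BHS}.
Parities were computed for simple supercuspidal representations in \cite{Oi} and \cite{Mie}, and for odd $p$, in the language of distinction, in \cite{Sec}.
As for the method, the plan of descending from $\GL_{N}$ through the character relation, and of finding the parity by comparing two cosets, is taken from \cite{Oi}.
The link between base change and Shintani descent on compact open subgroups goes back to Kottwitz \cite{Kot}, and the use of the dominance order to Schneider and Zink \cite{SZ}.
Like \cite{Oi}, we take the endoscopic classification as an input.
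We prove nothing for ramified $E/F$.

The paper is organized as follows.
Section \ref{sec:GL} concerns types for $\GL_{N}(E)$.
In Section \ref{sec:desc} we set up the descent, and in Section \ref{sec:endo} we combine it with endoscopy.
In Section \ref{sec:U} we construct $\pi_{X}$, and in Section \ref{sec:main} we prove the main theorem.

\medbreak
\noindent{\bfseries Notation.}
\begin{description}
\item[fields]
We write $c$ for the conjugation of $E/F$, $k\subset k_{E}$ for the residue fields, and $q=|k|$.
We put $\chi(x)=(-1)^{\mathrm{val}(x)}$ for $x\in E^{\times}$; twisting by $\chi$ changes parities.
We fix $\epsilon\in\mcO_{E}^{\times}$ of trace zero, and a character $\psi$ of $F$ trivial on $\mcO_{F}$ but not on $\mfp_{F}^{-1}$.
We put $\psi_{E}=\psi\circ\Tr_{E/F}$.

\item[hermitian spaces]
For a hermitian space $(V,h)$ we write $x^{*}$ for the adjoint of $x\in\End_{E}(V)$ and put $\sigma(g)=(g^{*})^{-1}$.
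If $D$ is a Gram matrix, then $V\cong V^{\pm}$ with $\pm1=\chi(\det D)$, and the Kottwitz sign of $\U(V)$ is $e_{V}=(\pm1)^{N-1}$.
Let $D_{0}$ be the anti-diagonal matrix with $(i,N+1-i)$-entry $(-1)^{i-1}\epsilon^{N-1}$, and $\sigma_{0}$ its involution.
After choosing a basis, we regard $\sigma$ as the element $D^{-1}D_{0}\sigma_{0}$ of order two in
$G^{+}:=\GL_{N}(E)\rtimes\lan\sigma_{0}\ran$.
Every element of order two outside $\GL_{N}(E)$ comes from a hermitian form in this way.

\item[Whittaker data]
On upper unitriangular matrices we use $\psi_{E}(\sum x_{i,i+1})$ for $\GL_{N}(E)$, and $\psi(\sum x_{i,i+1})$ for $\U_{N}(F)$.
A $\sigma_{0}$-stable generic irreducible representation is extended to $G^{+}$ so that $\sigma_{0}$ fixes its Whittaker functional.

\item[representations]
We write $\times$ for normalized parabolic induction and $\Pi^{\theta}$ for an isotypic subspace.
For supercuspidal $\rho$, $\St(\rho,b)$ and $\mathrm{Z}(\rho,b)$ are the Steinberg and Zelevinsky representations of the segment of length $b$ centered at $\rho$.
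For an inertial class $\mfs$ we write $\Theta(\mfs)$ for its endo-class and put $m(\mfs)=n(\mfs)/\deg\Theta(\mfs)$.
If $\Theta(\mfs)$ has residue degree $f$, then $fm(\mfs)$ is the number of unramified characters fixing a member of $\mfs$.
For $\mfs\in\mathcal{S}$ this number is odd, since $\chi$ does not fix $\rho_{\mfs}^{+1}$.

\item[partitions]
Partitions are added row by row, $\leq$ is the dominance order on partitions of the same size, and $s_{\mu}$ is the Schur function.
\end{description}

\section{Types for $\GL_{N}$}\label{sec:GL}

\subsection{Semisimple characters}
Let $V$ be an $E$-vector space of dimension $N$.
We rescale lattice sequences to lattice functions $\Lambda$ with rational jumps and $\Lambda(r+1)=\mfp_{E}\Lambda(r)$.
We put $\gr_{r}\Lambda=\Lambda(r)/\Lambda(r+)$, and write $\mfa$ for the order stabilizing $\Lambda$.

By a \textit{semisimple datum} $(\Lambda,\beta,\theta)$ we mean a semisimple stratum $[\Lambda,n,0,\beta]$ together with a semisimple character $\theta\in\mathcal{C}(\Lambda,0,\beta)$.
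Thus $E[\beta]=\prod_{i}E_{i}$ is a product of fields, $V=\bigoplus V^{i}$, and $\Lambda=\bigoplus\Lambda^{i}$ with $\Lambda^{i}$ an $\mcO_{E_{i}}$-lattice function.
One component of $\beta$ may be zero.
Let $e_{i}$ be the ramification index of $E_{i}/E$, $k_{i}$ the residue field of $E_{i}$, $B$ the centralizer of $\beta$ in $\End_{E}(V)$, and $\mfb=\mfa\cap B$.
We use the following properties.

\begin{itemize}
\item[(S1)]
Attached to $(\Lambda,\beta)$ are an $\mcO_{E}$-order $\mfj$ with $\mfb\subset\mfj\subset\mfa$, whose radical $\mfj^{1}$ satisfies $\mfj/\mfj^{1}=\mfb/\rad\mfb$, and an open ideal $\mfh^{1}\subset\mfj^{1}$ of $\mfj$.
Put $J=\mfj^{\times}$, $J^{1}=1+\mfj^{1}$ and $H^{1}=1+\mfh^{1}$.
Then $\theta$ is a character of $H^{1}$ normalized by $J$.
There is a unique irreducible representation $\eta$ of $J^{1}$ containing $\theta$, and $(\dim\eta)^{2}=[J^{1}:H^{1}]$.

\item[(S2)]
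Let $P=LU$ be a parabolic subgroup whose Levi factor $L$ is defined by a family of orthogonal idempotents of $\mfb$.
Then $\theta$ is trivial on $H^{1}\cap U$.
The groups $H^{1}\cap L$, $J^{1}\cap L$, $J\cap L$ are the products of the groups of the restricted strata, and $\theta|_{H^{1}\cap L}$ is the product of the transfers of $\theta$.
In particular $\theta$ gives a simple character on each $V^{i}$, with endo-class $\Theta_{i}$, say.

\item[(S3)]
Let $\Lambda'$ be another sum of $\mcO_{E_{i}}$-lattice functions and $\theta'$ the transfer of $\theta$ to $(\Lambda',\beta)$.
Then $\theta$ and ${}^{g}\theta'$ agree on $H^{1}\cap{}^{g}H'^{1}$ if and only if $g\in J^{1}B^{\times}J'^{1}$.
In that case $\Hom_{J^{1}\cap{}^{g}J'^{1}}(\eta,{}^{g}\eta')$ is a line.

\item[(S4)]
The $\Theta_{i}$ are distinct.
Put $m_{i}=\dim_{E_{i}}V^{i}$.
The formal sum $\sum m_{i}\Theta_{i}$ is a complete invariant of the intertwining class of $\theta$, and every formal sum of degree $N$ occurs.
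If two data have the same formal sum and $\Lambda^{i}\cong\Lambda'^{i}$ as $\mcO_{E}$-lattice functions for all $i$, then some $g\in\GL(V)$ carries $(\Lambda,\theta)$ to $(\Lambda',\theta')$ and each $V^{i}$ to $V'^{i}$.
\end{itemize}

For (S1) see \cite[\S3]{St05}; for (S2), \cite[\S5]{St08}; for (S3), \cite{Sk} and \cite[Theorem 4.1]{KS}, which applies to $\GL(V)$ as noted there; and for (S4), \cite[Theorem 7.2]{Sk} and \cite[Theorems 10.1 and 10.2]{SS}.
Some of these papers assume $p\neq2$ because they go on to treat classical groups.
Their statements on $\GL(V)$ do not use this assumption; for treatments of $\GL(V)$ with arbitrary $p$, see \cite[\S7]{Dat}, \cite{Sk} and \cite{HKSS}.

By (S3), $J$ is the stabilizer of the pair $(\Lambda,\theta)$.
As $|k_{E}|>2$, the order $\mfj$ is spanned by $J$.
Hence $\mfj$, $\mfj^{1}$ and $\mfh^{1}$ depend only on $(\Lambda,\theta)$.

Let $P=LU$ be as in (S2), with opposite $\ol{P}=L\ol{U}$.
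Since $\mfh^{1}$ and $\mfj^{1}$ are ideals of $\mfj$, the groups $H^{1}$ and $J^{1}$ have Iwahori decompositions.
Let $\eta_{L}$ be the irreducible representation of $J^{1}\cap L$ containing $\theta|_{H^{1}\cap L}$, inflated to $J^{1}\cap P$.
We define a representation of $J_{P}^{1}=H^{1}(J^{1}\cap P)$ by $\eta_{P}(xy)=\theta(x)\eta_{L}(y)$.

\begin{lem}\label{lem:heis}
We have $\eta\cong\Ind_{J_{P}^{1}}^{J^{1}}\eta_{P}$ and $\eta^{J^{1}\cap U}\cong\eta_{L}$.
The averaging map $\eta^{J^{1}\cap\ol{U}}\to\eta^{J^{1}\cap U}$ is bijective.
\end{lem}

\begin{proof}
Both $\Ind\eta_{P}$ and $\Ind\eta_{\ol{P}}$ are multiples of $\eta$, and the product of their dimensions is $[J^{1}:H^{1}]$.
So both are $\eta$.
In $\Ind\eta_{P}$, evaluation at $1$ identifies the $(J^{1}\cap\ol{U})$-fixed vectors with $\eta_{L}$.
By symmetry $\eta^{J^{1}\cap U}\cong\eta_{L}$, so this subspace consists exactly of the functions supported on $J_{P}^{1}$.
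The last assertion follows.
\end{proof}

\subsection{Multiplicities}\label{subsec:mult}
We first consider a simple character with endo-class $\Theta$ and field $E[\beta]$, of residue field $k_{\beta}$.
For $n\geq1$, transfer it to a maximal simple character of $\GL_{E}(E[\beta]^{n})$.
A $\beta$-extension $\kappa_{n}$, which is unique up to a character of $\GL_{n}(k_{\beta})$, defines an exact functor $\mathsf{K}_{n}=\Hom_{J^{1}}(\kappa_{n},-)$ with values in representations of $\GL_{n}(k_{\beta})$.
We recall the following from \cite[\S\S5--6]{SZ} and \cite[\S5]{MS}; the last item is \cite[(5.2.5)]{BK93} and Frobenius reciprocity.

\begin{itemize}
\item[(K1)]
For irreducible $\Pi$, we have $\mathsf{K}_{n}(\Pi)\neq0$ exactly when all members of its cuspidal support have endo-class $\Theta$.
The functor $\mathsf{K}_{n}$ induces a bijection $\mfs\mapsto t_{\mfs}$ from the inertial classes with $\Theta(\mfs)=\Theta$ and $m(\mfs)=n$ to the irreducible cuspidal representations of $\GL_{n}(k_{\beta})$.
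\item[(K2)]
Given $\kappa_{n}$ and $n=\sum n_{j}$, there are $\beta$-extensions $\kappa_{n_{j}}$ such that $\mathsf{K}_{n}(\times_{j}\Pi_{j})=\times_{j}\mathsf{K}_{n_{j}}(\Pi_{j})$.
For these choices and $\rho\in\mfs$, the image of $\St(\rho,b)$ is the generic constituent of $t_{\mfs}^{\times b}$, and that of $\mathrm{Z}(\rho,b)$ is its Alvis--Curtis dual.
\item[(K3)]
For an $\mcO_{E[\beta]}$-lattice chain with graded dimensions $(n_{0},n_{1})$, there is a $\beta$-extension whose functor is $\mathsf{K}_{n_{0}+n_{1}}$ followed by parabolic restriction to $\GL_{n_{0}}(k_{\beta})\times\GL_{n_{1}}(k_{\beta})$.
\end{itemize}

Among the classes $\mfs$ of endo-class $\Theta$ with $m(\mfs)=1$, exactly one has a simple type whose determinant is of $p$-power order.
We call it $\mfs_{\Theta}$.
Being canonical, it lies in $\mathcal{S}$ when $\Theta$ is conjugate self-dual.
For $\rho\in\mfs_{\Theta}$, the representation $\mathsf{K}_{n}(\mathrm{Z}(\rho,n))$ is a character by (K2), and we normalize $\kappa_{n}$ so that it is trivial.
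Then (K2) holds for the normalized $\kappa_{n}$ and $\kappa_{n_{j}}$, as one sees by taking $\Pi_{j}=\rho^{\times n_{j}}$ and comparing cuspidal supports.

By \cite{Zel}, the irreducible representations of the groups $\GL_{n}(k_{\beta})$ are labelled by partition-valued functions on the set of the $t_{\mfs}$.
Parabolic induction corresponds to multiplication of Schur functions, and we give the generic constituent of $t^{\times b}$ the label $(b)$.

\begin{defn}
A semisimple datum is a \textit{vertex datum} if every $\Theta_{i}$ is conjugate self-dual and the jumps of $\Lambda^{i}$ lie in $\frac{1}{2e_{i}}\Z$.
Its \textit{invariant} is the family $(\Theta_{i},m_{i,0},m_{i,1})_{i}$, where
\[
m_{i,0}=\dim_{k_{i}}\gr_{\frac12+\frac{1}{2e_{i}}}\Lambda^{i},\qquad m_{i,1}=\dim_{k_{i}}\gr_{\frac12}\Lambda^{i}.
\]
\end{defn}

We have $m_{i}=m_{i,0}+m_{i,1}$.
By (S3) and (S4), every such family of total degree $N$ occurs, and it determines $(\Lambda,\theta)$ up to conjugacy.
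The jumps of each $\Lambda^{i}$ are equally spaced, so $\Lambda^{i}$ is a rescaled lattice chain.
The irreducible representations of
\[
M:=J/J^{1}=\prod_{i}\GL_{m_{i,0}}(k_{i})\times\GL_{m_{i,1}}(k_{i})
\]
are denoted by $\tilde{\tau}(\mu_{0},\mu_{1})$.
Here $\mu_{\nu}$ is a partition-valued function on inertial classes, supported on those of endo-class some $\Theta_{i}$, with
\begin{equation}\label{eq:size}
\sum_{\Theta(\mfs)=\Theta_{i}}m(\mfs)\,|\mu_{\nu}(\mfs)|=m_{i,\nu}.
\end{equation}
We choose $\rho_{i}\in\mfs_{\Theta_{i}}$ and put
\[
\Pi_{0}:=\times_{i}\,\mathrm{Z}(\rho_{i},m_{i}),\qquad\kappa:=\Pi_{0}^{\theta}.
\]

\begin{prop}\label{prop:mult}
The representation $\kappa$ of $J$ extends $\eta$ and does not depend on the $\rho_{i}$.
Let $\Pi=\times_{l}\St(\rho'_{l},b_{l})$ be a representation of $\GL(V)$, and let $b(\mfs)$ be the partition formed by the $b_{l}$ with $\rho'_{l}\in\mfs$.
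If $\kappa\otimes\tilde{\tau}(\mu_{0},\mu_{1})$ occurs in $\Pi$, then
\[
b(\mfs)\leq\mu_{0}(\mfs)+\mu_{1}(\mfs)\quad\text{for every inertial class $\mfs$}.
\]
If equality holds for every $\mfs$, then it occurs exactly once.
\end{prop}

\begin{proof}
Take $L=\prod\GL(V^{i})$, and let $\kappa_{L}$ be the product of the $\beta$-extensions in (K3).
The formula defining $\eta_{P}$ extends $\kappa_{L}$ to $H^{1}(J\cap P)$.
Its induction $\kappa'$ to $J$ extends $\eta$, by Lemma \ref{lem:heis}.

Every $g\in B^{\times}\subset L$ intertwines $\eta_{L}$, hence $\eta_{P}$.
By (S3) and $\eta=\Ind\eta_{P}$, only one $J_{P}^{1}$-double coset in $J^{1}gJ^{1}$ intertwines $\eta_{P}$.
So the intertwining of $\eta_{P}$ lies in $J_{P}^{1}LJ_{P}^{1}$.
By \cite[Theorems 7.2 and 7.9]{BK98}, the Jacquet map then gives an isomorphism of representations of $M$
\[
\Hom_{J^{1}}(\kappa',\Pi')\cong\Hom_{J^{1}\cap L}(\kappa_{L},\Pi'_{U})
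\]
for every smooth $\Pi'$.
Let $\Pi'$ be irreducible.
By (K1) and the geometric lemma, the right-hand side vanishes unless $\Pi'=\times_{i}\Pi_{i}$, with $\Pi_{i}$ a representation of $\GL(V^{i})$ whose cuspidal support has endo-class $\Theta_{i}$.
In that case it is the parabolic restriction of $\boxtimes_{i}\mathsf{K}_{m_{i}}(\Pi_{i})$ to $M$.

For $\Pi'=\Pi_{0}$ we get the trivial character, so $\kappa\cong\kappa'$.
By exactness and (K2), the multiplicity in the statement is the product over $\mfs$ of the coefficient of the monomial $x^{b(\mfs)}$ in $s_{\mu_{0}(\mfs)}s_{\mu_{1}(\mfs)}$.
Since the highest monomial of $s_{\mu}$ is $x^{\mu}$, with coefficient one, we get the assertion.
\end{proof}

\begin{lem}\label{lem:levi}
Let $V=V_{1}\oplus V_{2}$ be defined by an idempotent of $\mfb$, and let $P=LU$ be the stabilizer of $V_{1}$.
Let $\kappa^{(1)}$ and $\kappa^{(2)}$ be attached to the restricted vertex data, and let $\mathsf{U}$ be the image of $J\cap U$ in $M$.
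Then, for $\tilde{\lambda}=\kappa\otimes\tilde{\tau}$, we have
\[
\tilde{\lambda}^{J\cap U}\cong(\kappa^{(1)}\boxtimes\kappa^{(2)})\otimes\tilde{\tau}^{\mathsf{U}},
\]
and the averaging map $\tilde{\lambda}^{J\cap\ol{U}}\to\tilde{\lambda}^{J\cap U}$ is bijective.
\end{lem}

\begin{proof}
On $\kappa^{J^{1}\cap U}\cong\eta_{L}$ the action of $J\cap U$ commutes with that of $J^{1}\cap L$.
So it is given by a character of $\mathsf{U}$, which is invariant under the scalars $k_{E}^{\times}$ acting on $V_{1}$ and therefore trivial.
By Jacquet's lemma, $\kappa=\Pi_{0}^{\theta}$ maps onto the $\theta|_{H^{1}\cap L}$-isotypic part of $(\Pi_{0})_{U}$, and by the geometric lemma the latter contains $\kappa^{(1)}\boxtimes\kappa^{(2)}$.
Hence $\kappa^{J^{1}\cap U}\cong\kappa^{(1)}\boxtimes\kappa^{(2)}$, which gives the formula.
The averaging map is the tensor product of the one in Lemma \ref{lem:heis} and of $\tilde{\tau}^{\ol{\mathsf{U}}}\to\tilde{\tau}^{\mathsf{U}}$, and the latter is bijective by \cite{HL}.
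\end{proof}

\section{Descent of twisted characters}\label{sec:desc}

\subsection{Algebra groups}
Let $R$ be an $\mcO_{E}$-algebra which is finitely generated as a module, with a $c$-semilinear anti-involution $*$.
For a $*$-stable $\mcO_{E}$-submodule $\mfn\subset R$ closed under multiplication, we call
\[
K=(1+\mfn)\cap R^{\times}
\]
an \textit{algebra group}.
It is a compact group with the involution $\sigma(x)=(x^{*})^{-1}$.
Intersections of algebra groups are algebra groups, and so is $K_{u}:=K\cap\mcO_{E}[u]$ for $u\in K^{\sigma}$.

\begin{lem}\label{lem:lang}
Every $y\in K$ with $y^{*}=y$ is of the form $xx^{*}=x\sigma(x)^{-1}$ with $x\in K$.
If $K$ is commutative, every element of $K^{\sigma}$ is of the form $x\sigma(x)$.
\end{lem}

\begin{proof}
We may assume that $R=\mcO_{E}+\mfn$, and filter $K$ by the powers of $\rad R$.
The first quotient is the unit group of a semisimple $k_{E}$-algebra, and the others are $k_{E}$-vector spaces.
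Each is the group of $k_{E}$-points of a connected algebraic group over $k$, on which $\sigma$ acts as the Frobenius.
We conclude by Lang's theorem and successive approximation.
\end{proof}

In particular $K^{\sigma}\to(K/K')^{\sigma}$ is onto for every normal algebra subgroup $K'$.

For $u\in K^{\sigma}$ we choose $\delta(u)\in K_{u}$ with $\delta(u)\sigma(\delta(u))=u$.
By Lemma \ref{lem:lang}, it exists and is unique up to $\sigma$-conjugation $\delta\mapsto x\delta\sigma(x)^{-1}$ in $K_{u}$.
If $f$ is a \textit{twisted class function} on $K$, that is, a function invariant under $\sigma$-conjugation, then its \textit{descent}
\[
f^{\flat}(u):=f(\delta(u))
\]
is a class function on $K^{\sigma}$.
This is Shintani descent, written without leaving $R$.
It commutes with products, with restriction to algebra subgroups, and with inflation from quotient algebras.

\begin{lem}\label{lem:shintani}
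The map $u\mapsto\delta(u)$ induces a bijection from the conjugacy classes of $K^{\sigma}$ to the $\sigma$-conjugacy classes of $K$.
For locally constant $f$, the averages of $f$ and $f^{\flat}$ are equal.
\end{lem}

\begin{proof}
Let $\delta\in K$ and $w=(\delta\sigma)^{2}$.
The anti-automorphism $x\mapsto\delta x^{*}\delta^{-1}$ sends $w$ to $w^{-1}$, so it is an involution of $\mcO_{E}[w]$.
Lemma \ref{lem:lang} for this involution gives an element $y$ such that
\begin{equation}\label{eq:inv}
y\in K\cap\mcO_{E}[w],\qquad(y^{-1}\delta\sigma)^{2}=1.
\end{equation}
By the same lemma, $y^{-1}\delta\sigma=z\sigma z^{-1}$ with $z\in K$.
Then $u=z^{-1}wz$ lies in $K^{\sigma}$, and $z^{-1}\delta\sigma(z)=z^{-1}yz$ is a choice of $\delta(u)$.
This proves the surjectivity.

Suppose that $x\delta(u)\sigma(x)^{-1}=\delta(u')$.
Then $xux^{-1}=u'$, so $xx^{*}=(x\delta(u)x^{-1})^{-1}\delta(u')$ lies in $K_{u'}$.
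Write $xx^{*}=zz^{*}$ with $z\in K_{u'}$.
Then $z^{-1}x\in K^{\sigma}$ conjugates $u$ to $u'$, which proves the injectivity.

An element which $\sigma$-centralizes $\delta(u)$ commutes with $u$, hence with $\delta(u)$, and is therefore fixed by $\sigma$.
So the $\sigma$-centralizer of $\delta(u)$ is the centralizer of $u$ in $K^{\sigma}$.
This gives the equality of averages for finite $K$, and the general case follows by reduction modulo powers of $\mfp_{E}$.
\end{proof}

Thus descent is an isometry.
For a representation $\xi$ of $K\rtimes\lan\sigma\ran$, its \textit{twisted character} is $\delta\mapsto\tr\xi(\delta\sigma)$.
We say that $\xi$ \textit{descends to} a representation $\xi^{\flat}$ of $K^{\sigma}$ if the descent of this function is $\pm\tr\xi^{\flat}$.
For a $\sigma$-stable irreducible representation of $K$, this notion does not depend on the extension to $K\rtimes\lan\sigma\ran$.
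If $\xi$ and $\xi'$ descend, then
\begin{equation}\label{eq:isom}
\dim\Hom_{K^{\sigma}}(\xi^{\flat},\xi'^{\flat})=\pm\tr\bigl(\sigma\mid\Hom_{K}(\xi,\xi')\bigr).
\end{equation}

\subsection{One-dimensional characters}
\begin{lem}\label{lem:char}
Let $H=1+\mfh$ be an algebra group with $\mfh$ topologically nilpotent, and $\theta$ a $\sigma$-invariant character of $H$.
Then $\theta^{\flat}$ is a character of $H^{\sigma}$.
\end{lem}

\begin{proof}
Let $\zeta\in E$ be a root of unity of order $q+1\geq3$.
Then $\zeta c(\zeta)=1$, and $1-\zeta^{2}$ is a unit.
Both $\delta_{\zeta}(u):=(1-\zeta u)/(1-\zeta)$ and $\delta_{\zeta^{2}}(u)$ are choices of $\delta(u)$.
For $u,v\in H^{\sigma}$ we have
\[
\delta_{\zeta}(u)^{-1}\delta_{\zeta^{2}}(uv)\delta_{\zeta}(v)^{-1}=\frac{1-\zeta}{1+\zeta}\cdot\bigl((1-\zeta u)^{-1}+(1-\zeta v)^{-1}-1\bigr).
\]
Each of the two factors on the right changes sign under $*$.
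So this element of $H$ is of the form $x\sigma(x)^{-1}$, and $\theta$ is trivial on it.
\end{proof}

\begin{lem}\label{lem:isotypic}
Assume moreover that $\mfh$ is an ideal of $\mfn$ and that $K$ normalizes $\theta$.
Then a twisted class function $f$ on $K$ transforms under left translation by $H$ according to $\theta$ if and only if $f^{\flat}$ transforms under $H^{\sigma}$ according to $\theta^{\flat}$.
In particular, descent commutes with the projections onto the $\theta$- and $\theta^{\flat}$-isotypic parts.
\end{lem}

\begin{proof}
The group $K'=\{(x',x)\in K\times K\mid x'x^{-1}\in H\}$ is an algebra group in $R\times R$, with the character $\theta'(x',x)=\theta(x'x^{-1})$.
The condition on $f$ is the equality $f(x')=\theta'(x',x)f(x)$ of twisted class functions on $K'$.
By Lemma \ref{lem:shintani}, it therefore suffices to show that
\[
\theta'^{\flat}(u',u)=\theta^{\flat}(u'u^{-1})\quad\text{for }(u',u)\in K'^{\sigma}.
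\]
Both sides are class functions.
Let $(u',u)=(s',s)(v',v)$ be the decomposition into commuting prime-to-$p$ and pro-$p$ parts.
By the Schur--Zassenhaus theorem we may conjugate by $H^{\sigma}\times1$ and assume $s'=s$.
The function $\theta'^{\flat}$ is multiplicative on commutative algebra subgroups and trivial on the diagonal, so we may replace $(u',u)$ by $(v',v)$.
We may then replace $\mfn$ by the topologically nilpotent algebra $\mfh+(v-1)\mcO_{E}[v]$.
Now Lemma \ref{lem:char} applies to $\theta'$, and we conclude by writing $(v',v)=(v'v^{-1},1)(v,v)$.
\end{proof}

\section{Twisted endoscopy for $\GL_{N}$}\label{sec:endo}

\subsection{The endoscopic classification}
From now on, a \textit{parameter} is an $N$-dimensional tempered conjugate self-dual representation of $W_{E}\times\SL_{2}(\C)$ of parity $(-1)^{N-1}$.
We write $\Theta_{\pi}$ for the character of $\pi$.

\begin{thm}[{\cite[Theorems 2.5.1 and 3.2.1]{Mok}, \cite[Theorem 1.6.1]{KMSW}}]\label{thm:LLC}
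The tempered dual of $\U(V)$ is the disjoint union of finite sets $\mathcal{P}_{\phi}(V)$, where $\phi$ runs over the parameters.
There is a bijection $\pi\mapsto\lan\,\cdot\,,\pi\ran$ from $\mathcal{P}_{\phi}(V^{+})\sqcup\mathcal{P}_{\phi}(V^{-})$ to the characters of the component group of $\phi$, with $\lan-1,\pi\ran=\pm1$ on $\mathcal{P}_{\phi}(V^{\pm})$.
The standard and twisted endoscopic character relations hold.
In particular, if $u=\delta\sigma(\delta)$ is a regular semisimple element of $\U(V)$, then
\begin{equation}\label{eq:ECR}
\Theta_{\Pi_{\phi}}(\delta\sigma)=e_{V}\sum_{\pi\in\mathcal{P}_{\phi}(V)}\Theta_{\pi}(u).
\end{equation}
\end{thm}

In \eqref{eq:ECR} we have used that the transfer factor for $\xi_{+1}$ is trivial (\cite[1.10]{Wal}; see \cite[\S4.3]{Oi}), and for $V^{-}$ we have composed with the transfer between inner forms.

\begin{thm}[{\cite[Th\'eor\`eme 8.4.4]{Moe}; see \cite{MR} for non-quasi-split groups}]\label{thm:Moeglin}
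Let $\pi\in\mathcal{P}_{\phi}(V)$ be supercuspidal.
Then $\Pi_{\phi}$ is a product of distinct representations $\St(\rho,b)$, each of parity $(-1)^{N-1}$.
If $\St(\rho,b)$ occurs and $b>2$, then $\St(\rho,b-2)$ occurs.
If it occurs and $b\geq2$, then $\lan z_{\rho,b}z_{\rho,b-2},\pi\ran=-1$.
Here $z_{\rho,b}$ is $-1$ on the corresponding summand of $\phi$ and $1$ elsewhere, and $z_{\rho,0}=1$.
\end{thm}

The following variant of \eqref{eq:ECR} is needed only for part (3) of the main theorem.
Let $\phi=\phi_{1}\oplus\phi_{2}$, where $\phi_{l}$ has dimension $N_{l}$ and parity $(-1)^{N-1}$, and put $z=(-1,1)$.
Let $\Pi_{\phi,z}$ be the representation of $\GL_{N}(E)$ corresponding to $(\phi_{1}\otimes\chi)\oplus\phi_{2}$.
For $\phi_{1}=0$ it is $\Pi_{\phi}$.

\begin{prop}\label{prop:ECRz}
Let $u\in\U(V)$ be regular semisimple and contained in a compact subgroup.
Let $\delta\in\mcO_{E}[u]^{\times}$ satisfy $\delta\sigma(\delta)=u$.
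Then
\[
\Theta_{\Pi_{\phi,z}}(\delta\sigma)=e_{V}\sum_{\pi\in\mathcal{P}_{\phi}(V)}\lan z,\pi\ran\Theta_{\pi}(u).
\]
\end{prop}

\begin{proof}
The group $\mathbf{H}=\U_{N_{1}}\times\U_{N_{2}}$ is endoscopic for $\U(V)$ through the pair of characters $(\omega_{1},\omega_{2})=(\chi^{N_{2}},\chi^{N_{1}})$, and twisted endoscopic for $\GL_{N}(E)$ through $(\omega_{1},\omega_{2})=(\chi^{N_{2}+1},\chi^{N_{1}})$.
One parameter of $\mathbf{H}$, namely $(\phi_{1}\chi^{N_{2}},\phi_{2}\chi^{N_{1}})$, gives rise to both $\phi$ and $\Pi_{\phi,z}$.
So each side is a sum, over the same stable classes $\gamma$ of $\mathbf{H}(F)$, of the stable character at $\gamma$ times a ratio of discriminants times a transfer factor.
Only the transfer factors can differ.

Let $P=P_{1}P_{2}$ be the factorization of the characteristic polynomial of $u$ given by $\gamma$.
By local constancy we may assume $P(-1)\neq0$.
Write $E[u]=\prod F_{i}$ with $F_{i}=F_{\pm i}\otimes_{F}E$ for fields $F_{\pm i}$, and $u=(y_{i})$.
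Let $I_{1}$ be the set of indices belonging to $P_{1}$.
On $V\cong\prod F_{i}$, the form $h$ is the trace form with coefficients $c_{i}\in F_{\pm i}^{\times}$.
The element $\delta\sigma$ corresponds to the sesquilinear form $h(\,\cdot\,,\delta^{-1}\cdot\,)$, whose coefficients $x_{i}$ are unit multiples of the $c_{i}$.
By \cite[1.10]{Wal}, each transfer factor is a constant multiple of
\[
\omega_{1}\Bigl(\frac{P_{1}(0)}{P_{1}(-1)}\Bigr)\,\omega_{2}\Bigl(\frac{P_{2}(0)}{P_{2}(-1)}\Bigr)\prod_{i\in I_{1}}\chi\bigl(\Nr_{F_{i}/E}(C_{i})\bigr).
\]
Up to constants, squares and powers of the unit $y_{i}$, the element $C_{i}$ is
\[
c_{i}\,\frac{P'(y_{i})}{P(-1)}(1+y_{i})^{N}\qquad\text{or}\qquad x_{i}^{-1}\frac{P'(y_{i})}{P(-1)}(1+y_{i})^{N+1}
\]
in the untwisted and the twisted case respectively.
The constants do not depend on $V$, because the factor for a pure inner twist is obtained from that for $V^{+}$ by the rule for stable conjugacy, which is its displayed dependence on the $c_{i}$.
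As $\prod_{i\in I_{1}}\Nr_{F_{i}/E}(1+y_{i})=\pm P_{1}(-1)$, the change in $\omega_{1}$ cancels the change in the exponent of $1+y_{i}$.
Hence the identity holds up to a constant depending only on $(N_{1},N_{2})$.

To find it, take $\phi_{1}$ and $\phi_{2}$ unramified, $\sigma=\sigma_{0}$ and $K=\GL_{N}(\mcO_{E})$, and average over $K^{\sigma}$ as in the proof of Corollary \ref{cor:ECR} below.
The left-hand side gives $1$, since the Whittaker functional does not vanish on the spherical vector.
So does the right-hand side, since the packet has one spherical member and its label is trivial (\cite[Theorem 2.5.1]{Mok}).
\end{proof}

\subsection{Restriction to algebra groups}
\begin{cor}\label{cor:ECR}
Let $K\subset\GL(V)$ be an open algebra group.
\begin{enumerate}
\item
If $\xi$ descends to $\xi^{\flat}$, then
\[
\tr\bigl(\sigma\mid\Hom_{K}(\xi,\Pi_{\phi,z})\bigr)=\pm\sum_{\pi\in\mathcal{P}_{\phi}(V)}\lan z,\pi\ran\dim\Hom_{K^{\sigma}}(\xi^{\flat},\pi),
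\]
with a sign independent of $\phi$ and $z$.
\item
Let $(H,\theta)$ be as in Lemma \ref{lem:isotypic}, with $H$ open.
Then the descent of the twisted character of $\Pi_{\phi}^{\theta}$ is $e_{V}$ times the character of $\bigoplus_{\pi\in\mathcal{P}_{\phi}(V)}\pi^{\theta^{\flat}}$.
\end{enumerate}
\end{cor}

\begin{proof}
The characters involved are locally integrable, by Harish-Chandra and \cite{Clo}, and locally constant on the regular sets.
Let $f$ be a locally constant twisted class function.
We apply Lemma \ref{lem:shintani} to $f(\delta)\Theta_{\Pi_{\phi,z}}(\delta\sigma)$, cut off to the set where the discriminant of $\delta\sigma(\delta)$ has valuation at most $n$, and let $n\to\infty$.
This gives, for probability measures,
\[
\int_{K}f(\delta)\Theta_{\Pi_{\phi,z}}(\delta\sigma)\,d\delta=e_{V}\sum_{\pi}\lan z,\pi\ran\int_{K^{\sigma}}f^{\flat}(u)\Theta_{\pi}(u)\,du.
\]
Then (1) is immediate, and (2) follows from Lemma \ref{lem:isotypic}.
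\end{proof}

\section{Types for $\U_{N}$}\label{sec:U}

\subsection{Self-dual vertex data}
For a hermitian form $h$ on $V$, we put
\[
(\sigma\Lambda)(r)=\{v\in V\mid h(v,\Lambda((-r)+))\subset\mfp_{E}\}.
\]
This extends the action of $\GL(V)$ on lattice functions to $G^{+}$, and $\gr_{r}\sigma\Lambda$ is dual to $\gr_{-r}\Lambda$.
We say that a vertex datum is \textit{self-dual} for $h$ if $\sigma$ fixes $(\Lambda,\theta)$.
We impose no condition on $\beta$.

\begin{prop}\label{prop:selfdual}
Let $(\Lambda,\beta,\theta)$ be a vertex datum.
\begin{enumerate}
\item
It is self-dual for some hermitian form $h$, which is unique up to $J$.
\item
For such $h$, the groups $H^{1}$, $J^{1}$ and $J$ are algebra groups, and $*$ preserves each simple factor of $\mfj/\mfj^{1}$.
Thus $J^{\sigma}/(J^{1})^{\sigma}=M^{\sigma}$ is a product of finite unitary groups of sizes $m_{i,\nu}$.
\item
We have $V\cong V^{+}$ if and only if $\dim_{k_{E}}\gr_{1/2}\Lambda$ is even.
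\end{enumerate}
\end{prop}

\begin{proof}
For any hermitian form, transport of structure shows that $(\sigma\Lambda,-\beta^{*},\theta\circ\sigma)$ is a vertex datum with the same invariant.
Its block of endo-class $\Theta_{i}$ is cut out by $\mathbf{1}_{i}^{*}$, where $\mathbf{1}_{i}$ is the projection onto $V^{i}$.

By (S4), some $\delta\sigma_{0}\in G^{+}$ fixes $(\Lambda,\theta)$.
Its square $w$ lies in $J$.
The argument for \eqref{eq:inv} gives $y\in\mcO_{E}[w]^{\times}\subset J$ such that $y^{-1}\delta\sigma_{0}$ has order two.
This element defines $h$.
As $\mfj$, $\mfj^{1}$ and $\mfh^{1}$ depend only on $(\Lambda,\theta)$, they are $*$-stable, and the uniqueness follows from Lemma \ref{lem:lang}.

For this $h$, we apply (S4) to $(\Lambda,\beta,\theta)$ and $(\Lambda,-\beta^{*},\theta)$.
It shows that $\mathbf{1}_{i}^{*}$ is $J$-conjugate to $\mathbf{1}_{i}$, so the two have the same image in $\mfj/\mfj^{1}$.
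The factor $(i,\nu)$ acts on $\gr_{r}\Lambda$ only for $r$ in one coset of $\frac{1}{e_{i}}\Z$, and this coset is stable under $r\mapsto-r$.
So $*$ does not exchange $(i,0)$ and $(i,1)$.
It is nontrivial on $k_{E}$, whence (2).

The lattice dual to $\Lambda(0)$ is $\Lambda((-1)+)$, so a Gram determinant has valuation $\sum_{0<r<1}\dim\gr_{r}\Lambda$.
The symmetry $r\mapsto1-r$ gives (3).
\end{proof}

\begin{prop}\label{prop:kappa}
For a self-dual vertex datum, $\kappa$ is $\sigma$-stable and descends to a representation $\kappa^{\flat}$ of $J^{\sigma}$.
This representation is $\theta^{\flat}$-isotypic and irreducible on $(J^{1})^{\sigma}$.
\end{prop}

\begin{proof}
Choose $\rho_{i}\in\mfs_{\Theta_{i}}$ conjugate self-dual of parity $(-1)^{N-m_{i}}$.
Then $\Pi_{0}$ is irreducible and $\sigma$-stable, so $\kappa=\Pi_{0}^{\theta}$ is $\sigma$-stable.

By the unitriangularity in the Langlands classification, the twisted character of $\Pi_{0}$ is an integral combination of those of $\sigma$-stable standard modules with the same cuspidal support.
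Such a module is a product of representations $\St(\rho_{i},b)|\det|^{t}$ with $t$ real.
The factors with $t\neq0$ come in pairs $\pm t$, and those with $t=0$ have $b\equiv m_{i}\pmod 2$.
Replacing every $t$ by $0$ therefore gives a representation $\Pi_{\phi}$, with $\phi$ of parity $(-1)^{N-1}$.
By Mackey's formula this does not change the restriction to the compact group $J\rtimes\lan\sigma\ran$, since positive characters are trivial on compact subgroups.

It now follows from Corollary \ref{cor:ECR} (2) that the descent of the twisted character of $\kappa$ is a $\theta^{\flat}$-isotypic virtual character.
By Lemma \ref{lem:shintani} it has norm one, both on $J^{\sigma}$ and on $(J^{1})^{\sigma}$.
\end{proof}

For a datum with invariant $(\Theta,n,0)$ we have $\kappa=\kappa_{n}$, so $\mathsf{K}_{n}$ commutes with $\sigma$.
Hence, for conjugate self-dual $\Theta$, a class $\mfs$ lies in $\mathcal{S}$ exactly when $t_{\mfs}$ is $\sigma$-stable.

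\subsection{Finite unitary groups}
The first part of the next lemma is the Shintani lifting for finite unitary groups, introduced by Kawanaka \cite{Kaw}.
We include a proof valid for every $p$.

\begin{lem}\label{lem:finite}
Let $\sigma$ be a unitary involution of $\mathsf{G}=\GL_{n}(k')$, where $k'$ is a finite field.
\begin{enumerate}
\item
Descent is a bijection from the $\sigma$-stable irreducible representations of $\mathsf{G}$ to the irreducible representations of $\mathsf{G}^{\sigma}$.
\item
The representation $\tilde{\tau}(\mu)$ with label $\mu$ descends to a cuspidal representation if and only if $\mu$ is supported on $\sigma$-stable cuspidal representations and all its values are staircases.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $k'=k_{E}$ and regard $\mathsf{G}$ as the reduction of $\GL_{n}(\mcO_{E})$.
The representation $\tilde{\tau}(\mu)$ is $\sigma$-stable exactly when $\mu(t^{\sigma})=\mu(t)$ for all $t$.
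For such $\mu$, form the product of representations $\St(\rho,b)$, one for each row $b$ of each $\mu(t)$, with $\rho$ unitary of depth zero and attached to $t$.
For $t\neq t^{\sigma}$ we choose the $\rho$ in conjugate dual pairs, and for $t=t^{\sigma}$ we choose $\rho$ of parity $(-1)^{n-b}$.
The product is some $\Pi_{\phi}$.
By (K2), its invariants under $1+\mfp_{E}\mathrm{M}_{n}(\mcO_{E})$ consist of $\tilde{\tau}(\mu)$, once, and of representations with strictly larger labels.
By Corollary \ref{cor:ECR} (2) and descending induction on $\mu$, the twisted character of $\tilde{\tau}(\mu)$ descends to a virtual character.
These twisted characters form an orthonormal basis of the twisted class functions, so (1) follows from Lemma \ref{lem:shintani}.

Suppose that $\mu$ is not as in (2).
Then we can remove the same corner from $\mu(t)$ and $\mu(t^{\sigma})$ for some $t\neq t^{\sigma}$, or a domino from $\mu(t)$ for some $t=t^{\sigma}$.
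Call the result $\mu'$.
The $\sigma$-stable representation $t\boxtimes\tilde{\tau}(\mu')\boxtimes t^{\sigma}$ occurs exactly once in the restriction of $\tilde{\tau}(\mu)$ along a proper $\sigma$-stable parabolic subgroup.
So this restriction has a nonzero twisted character.
By Lemma \ref{lem:isotypic}, applied to that parabolic subgroup and the trivial character of its unipotent radical, $\tilde{\tau}(\mu)^{\flat}$ is not cuspidal.

Finally, by \cite{Lus}, the cuspidal representations of $\mathsf{G}^{\sigma}$ are indexed by the monic polynomials of degree $n$ over $k'$ whose irreducible factors are all conjugate self-reciprocal and have triangular multiplicities.
By Green's parametrization, these are as many as the labels in (2).
This proves the converse.
\end{proof}

\subsection{Intertwining}
\begin{prop}\label{prop:inter}
Let $(\Lambda,\beta,\theta)$ and $(\Lambda',\beta',\theta')$ be vertex data which are self-dual for the same form $h$.
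Let $\tau$ and $\tau'$ be irreducible cuspidal representations of $M^{\sigma}$ and $M'^{\sigma}$.
If
\[
\Hom_{(J\cap J')^{\sigma}}(\kappa^{\flat}\otimes\tau,\kappa'^{\flat}\otimes\tau')\neq0,
\]
then $(\Lambda,\theta)=(\Lambda',\theta')$, and the two data have the same invariant.
\end{prop}

\begin{proof}
The characters $\theta^{\flat}$ and $\theta'^{\flat}$ agree on $(H^{1}\cap H'^{1})^{\sigma}$.
By Lemma \ref{lem:shintani}, $\theta$ and $\theta'$ agree on $H^{1}\cap H'^{1}$, so they have the same formal sum.
Let $(\Lambda'',\beta,\theta'')$ be a transfer of the first datum which has the invariant of the second.
By (S4), some $g$ carries $(\Lambda'',\theta'')$ to $(\Lambda',\theta')$, and by (S3) we may take $g=xy$ with $x\in J^{1}$ and $y\in B^{\times}$.
Replacing both $\beta$ and $\beta'$ by $x\beta x^{-1}$, which changes neither invariant, we may assume that $\beta=\beta'$ and that $\theta'$ is the transfer of $\theta$.

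Decompose each $V^{i}$ into $E_{i}$-lines $W$ splitting both $\Lambda$ and $\Lambda'$.
On $W$, the function $\Lambda'$ is the translate of $\Lambda$ by a number $s(W)$.
Each line contributes to one factor $(i,\nu)$ of $M$.
The image of $(\mfb\cap\mfb')^{\times}$ in $M$ is the parabolic subgroup $\mathsf{Q}$ obtained by ordering the lines of each factor according to $s(W)$.
Its unipotent radical $\mathsf{U}$ is the image of $1+(\mfb\cap\rad\mfb')$.
The image of $J\cap J'^{1}$ in $M$ is a $p$-group which contains $\mathsf{U}$ and is normalized by $\mathsf{Q}$, so it equals $\mathsf{U}$.
In particular $\mathsf{U}$ and $\mathsf{Q}$ are $\sigma$-stable.

By (S3), $\Hom_{J^{1}\cap J'^{1}}(\kappa,\kappa')$ is a line, and $J\cap J'$ acts on it.
The subgroup $J\cap J'^{1}$ acts through a $\mathsf{Q}$-invariant character of $\mathsf{U}$, which is trivial because $|k_{E}|>2$.
We apply \eqref{eq:isom} to $J^{1}\cap J'^{1}$ and to $J\cap J'^{1}$.
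It shows that $\Hom_{(J^{1}\cap J'^{1})^{\sigma}}(\kappa^{\flat},\kappa'^{\flat})$ is a line on which $(J\cap J'^{1})^{\sigma}$ acts trivially.
This group acts trivially on $\tau'$ and maps onto $\mathsf{U}^{\sigma}$.
So the hypothesis implies that $\tau$ has a nonzero $\mathsf{U}^{\sigma}$-fixed vector.
As $\tau$ is cuspidal, $\mathsf{U}$ is trivial.

Thus $s(W)$ has a constant value $s$ on the lines of a given factor $(i,\nu)$.
Let $e\in\mfj\cap\mfj'$ be the projection onto their sum.
By Proposition \ref{prop:selfdual} (2), $e^{*}-e$ lies in the topologically nilpotent ideal $\mfj^{1}\cap\mfj'$ of $\mfj\cap\mfj'$.
So $e^{*}$ is conjugate to $e$ under $J\cap J'$, and on $e^{*}V$ the function $\Lambda'$ is the translate of $\Lambda$ by $s$.
On the other hand, $h$ puts $eV$ and $e^{*}V$ in duality, and $\Lambda$ and $\Lambda'$ are self-dual.
So it is also the translate by $-s$.
Hence $s=0$ for every factor, $\Lambda=\Lambda'$, and $\theta=\theta'$.
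\end{proof}

\subsection{Parametrization}
Let $X\in\SC(N)$, with staircases $\mu_{0}(\mfs)$ and $\mu_{1}(\mfs)$ as in the introduction.
They determine an invariant by \eqref{eq:size}.
For each invariant we fix one vertex datum, and a hermitian form as in Proposition \ref{prop:selfdual}.
This defines $V_{X}$ and $J$.
By Proposition \ref{prop:kappa} and Lemma \ref{lem:finite}, the representation
\[
\tilde{\lambda}_{X}:=\kappa\otimes\tilde{\tau}(\mu_{0},\mu_{1})
\]
descends to the irreducible representation $\lambda_{X}:=\kappa^{\flat}\otimes\tau_{X}$ of $J^{\sigma}$, where $\tau_{X}=\tilde{\tau}(\mu_{0},\mu_{1})^{\flat}$.
For a fixed invariant, $\tau_{X}$ runs once through the irreducible cuspidal representations of $M^{\sigma}$.
Since $[k_{i}:k_{E}]m(\mfs)$ is odd for $\mfs\in\mathcal{S}$, we have $V_{X}\cong V^{+}$ exactly when $\sum_{\mfs}|\mu_{1}(\mfs)|$ is even.

\begin{cor}\label{cor:irr}
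The representations $\pi_{X}=\cInd_{J^{\sigma}}^{\U(V_{X})}\lambda_{X}$ are irreducible and supercuspidal.
If $X\neq X'$ and $V_{X}\cong V_{X'}$, then $\pi_{X}\not\cong\pi_{X'}$.
\end{cor}

\begin{proof}
Suppose that an isometry $g$ intertwines $\lambda_{X'}$ with $\lambda_{X}$.
By Proposition \ref{prop:inter}, the invariants agree and $g$ fixes $(\Lambda,\theta)$.
Thus $g\in J^{\sigma}$ and $\lambda_{X}\cong\lambda_{X'}$.
As $\kappa^{\flat}$ is irreducible on $(J^{1})^{\sigma}$, we get $\tau_{X}\cong\tau_{X'}$, so $X=X'$.
Both assertions follow from Mackey's criterion.
\end{proof}

\section{Endoscopic lifting of supercuspidal representations}\label{sec:main}

\subsection{Parity of supercuspidal representations}
Let $\rho$ be a conjugate self-dual supercuspidal representation of $\GL(V)$.
It contains a maximal simple character $\theta$, which is part of a vertex datum $(\Lambda,\beta,\theta)$.
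Take $h$ as in Proposition \ref{prop:selfdual}.
Let $\mathbf{J}=E[\beta]^{\times}J$ be the normalizer of $\theta$, and $\boldsymbol{\lambda}=\rho^{\theta}$ the representation of $\mathbf{J}$ which induces $\rho$ (\cite[\S6.2]{BK93}).
Let $A$ be an involution intertwining $\boldsymbol{\lambda}$ with $\boldsymbol{\lambda}\circ\sigma$; it is unique up to sign.

\begin{prop}\label{prop:parity}
There is $y\in\mathbf{J}$ which satisfies $y^{*}=y$ and generates $\mathbf{J}/J$.
For any such $y$, the integer $\tr(A)\cdot\tr(\boldsymbol{\lambda}(y)A)$ is nonzero, and its sign is the parity of $\rho$.
\end{prop}

\begin{proof}
Let $e$ be the ramification index of $E[\beta]/E$.
We apply Proposition \ref{prop:selfdual} (1) to the translate of $\Lambda$ by $\frac{1}{2e}$.
The resulting involution is $y\sigma$, where $y^{*}=y$, and $y$ normalizes $\theta$ and translates $\Lambda$ by $\frac1e$.
This proves the existence.

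For any such $y$, the valuation $\pm N/e$ of $\det y$ is odd.
So twisting $\rho$ by $\chi$ changes the sign of the integer, as well as the parity, and we may assume that the parity is $(-1)^{N-1}$.
We take for $A$ the action of $\sigma$.
By Corollary \ref{cor:ECR} (2), the twisted character of $\boldsymbol{\lambda}|_{J}$ descends to $e_{V}$ times the character of a nonzero representation.
Evaluating at $u=1$, we see that $\tr(A)$ is nonzero with sign $e_{V}$.
In the same way $\tr(\boldsymbol{\lambda}(y)A)$ has sign $e_{V'}$, where $V'$ is the hermitian space defined by $y\sigma$.
Since $V\not\cong V'$, we have $e_{V}e_{V'}=(-1)^{N-1}$.
\end{proof}

\subsection{Exhaustion and $L$-parameters}
For a parameter $\phi$, let $b_{\phi}(\mfs)$ be the partitions attached to $\Pi_{\phi}$ in Proposition \ref{prop:mult}.
Thus $b_{\phi_{X}}=\mu_{0}+\mu_{1}$.
If all irreducible summands of $\phi$ have parity $(-1)^{N-1}$, then $b_{\phi}$ determines $\phi$.
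Let $\mathcal{C}$ be the disjoint union of the supercuspidal duals of $\U(V^{+})$ and $\U(V^{-})$.

\begin{lem}\label{lem:count}
There is an injection $Y\colon\mathcal{C}\to\SC(N)$ such that the parameter of $\pi$ is $\phi_{Y(\pi)}$.
\end{lem}

\begin{proof}
Let $\phi$ be the parameter of a member of $\mathcal{C}$.
By Theorem \ref{thm:Moeglin}, $b_{\phi}$ is supported on $\mathcal{S}$, and the rows of $b_{\phi}(\mfs)$ are $1,3,\ldots,2x-1$ and $2,4,\ldots,2y$ for some $x=x(\mfs)\geq0$ and $y=y(\mfs)\geq0$.
By the same theorem, the label of a supercuspidal member of the packet is determined by its values at the elements $z_{\rho,1}$.
So there are at most $2^{d}$ such members, where $d$ is the number of $\mfs$ with $x(\mfs)>0$.

On the other hand, the rows of $\mu_{0}+\mu_{1}$ are the positive terms of the two sequences
\[
a_{0}+a_{1},\ a_{0}+a_{1}-2,\ \ldots\qquad\text{and}\qquad|a_{0}-a_{1}|-1,\ |a_{0}-a_{1}|-3,\ \ldots.
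\]
So $\phi_{X}=\phi$ if and only if $\{a_{0}+a_{1},\,|a_{0}-a_{1}|-1\}=\{2x-1,\,2y\}$ for every $\mfs$.
This equation has two solutions $(a_{0},a_{1})$ if $x>0$, and one if $x=0$.
Hence exactly $2^{d}$ elements $X$ satisfy $\phi_{X}=\phi$.
\end{proof}

\begin{prop}\label{prop:main}
The map $X\mapsto\pi_{X}$ is a bijection $\SC(N)\to\mathcal{C}$, and the parameter of $\pi_{X}$ is $\phi_{X}$.
\end{prop}

\begin{proof}
Let $\phi$ be the parameter of $\pi_{X}$.
We apply Corollary \ref{cor:ECR} (1) with $\xi=\tilde{\lambda}_{X}$ and $z=1$.
The terms of the sum are nonnegative, and that of $\pi_{X}$ is positive.
So $\tilde{\lambda}_{X}$ occurs in $\Pi_{\phi}$, and Proposition \ref{prop:mult} gives $b_{\phi}(\mfs)\leq b_{\phi_{X}}(\mfs)$ for all $\mfs$.

By Corollary \ref{cor:irr} and Lemma \ref{lem:count}, $T(X):=Y(\pi_{X})$ is an injection of $\SC(N)$ into itself.
We have just shown that $b_{\phi_{T(X)}}\leq b_{\phi_{X}}$.
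In particular $T$ preserves the function $\mfs\mapsto|b_{\phi_{X}}(\mfs)|$, and only finitely many $X$ share this function.
So $T$ is a permutation with finite cycles, and the inequalities along a cycle must be equalities.
Thus $\phi_{T(X)}=\phi_{X}$.
Since $T$ is onto and $Y$ is injective, every member of $\mathcal{C}$ is some $\pi_{X}$.
\end{proof}

\subsection{Characters of component groups}
\begin{prop}\label{prop:label}
Put $\phi_{1}=\phi_{\mfs,j}$, $\phi_{2}=\phi'_{\mfs,j}$ and $z=z_{\mfs,j}$.
Then
\[
\lan z,\pi_{X}\ran=(-1)^{\mu_{1,j}(\mfs)+\Art(\phi_{1}\otimes\phi_{2}^{\vee})}.
\]
\end{prop}

\begin{proof}
If $\phi_{2}=0$, then $z=-1$, and the formula follows from Theorem \ref{thm:LLC} and the description of $V_{X}$.
So we assume $\phi_{2}\neq0$, and write $V=V_{X}$ and $\tilde{\lambda}=\tilde{\lambda}_{X}$.

\smallskip
\noindent\textit{Step 1: a family of induced representations.}
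Let $\Theta_{i}=\Theta(\mfs)$.
Choose a $*$-fixed idempotent of $\mfj/\mfj^{1}$ which has rank $m(\mfs)\mu_{\nu,j}(\mfs)$ in the factor $(i,\nu)$ for $\nu=0,1$, and is zero in the other factors.
Since $\Tr\mcO_{E}=\mcO_{F}$, it has a $*$-fixed lift $x\in\mfj$, and hence an idempotent lift $e_{1}=e_{1}^{*}\in\mcO_{F}[x]$.
After conjugating $\beta$ by $J^{1}$, we have $e_{1}\in\mfb$.
Put $e_{2}=1-e_{1}$ and $V_{l}=e_{l}V$.
Then $V=V_{1}\perp V_{2}$.
Choose orthogonal bases of $V_{1}$ and $V_{2}$, with Gram matrix $D=\mathrm{diag}(D_{1},D_{2})$.
Proposition \ref{prop:selfdual} (3) for $V_{1}$ gives
\begin{equation}\label{eq:disc}
\chi(\det D_{1})=(-1)^{\mu_{1,j}(\mfs)}.
\end{equation}

Let $P=LU$ be the stabilizer of $V_{1}$, so that $\sigma(P)=\ol{P}$.
Let $\Pi_{l}$ correspond to $\phi_{l}$, and let $I(s)$ and $\ol{I}(s)$ be induced from $\Pi_{1}|\det|_{E}^{s}\boxtimes\Pi_{2}$ through $P$ and $\ol{P}$.
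Put $s_{0}=\pi\sqrt{-1}/\log q^{2}$, so that $|\cdot|_{E}^{s_{0}}=\chi$.
Then $I(0)=\Pi_{\phi_{X}}$ and $I(s_{0})=\Pi_{\phi_{X},z}$.
By Proposition \ref{prop:mult}, $\Hom_{J}(\tilde{\lambda},I(s))$ is a line for every $s$.
For $s\in\{0,s_{0}\}$, let $\iota(s)$ be the sign by which $\sigma$ acts on it.
By Frobenius reciprocity, $\pi_{X}$ is the only irreducible representation containing $\lambda_{X}$, and contains it once.
So Corollary \ref{cor:ECR} (1) gives
\begin{equation}\label{eq:ratio}
\lan z,\pi_{X}\ran=\iota(s_{0})/\iota(0).
\end{equation}

Let $\mu_{\nu}^{(1)}$ be the $j$-th row of $\mu_{\nu}(\mfs)$, and let $\mu_{\nu}^{(2)}$ be obtained from $\mu_{\nu}$ by deleting this row.
By Pieri's rule, the parabolic restriction of $\tilde{\tau}(\mu_{0},\mu_{1})$ contains $\tilde{\tau}(\mu_{0}^{(1)},\mu_{1}^{(1)})\boxtimes\tilde{\tau}(\mu_{0}^{(2)},\mu_{1}^{(2)})$.
Lemma \ref{lem:levi} and Proposition \ref{prop:mult} therefore give a nonzero $\ell\in\Hom_{J\cap P}(\tilde{\lambda},\Pi_{1}\boxtimes\Pi_{2})$.
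Thus our line is spanned by the map $f_{s}\colon v\mapsto f_{s,v}$, where $f_{s,v}$ is supported on $PJ$ and $f_{s,v}(g)=\ell(\tilde{\lambda}(g)v)$ for $g\in J$.
We define $\ol{\ell}$ and $\ol{f}_{s}$ in the same way for $\ol{P}$.

\smallskip
\noindent\textit{Step 2: the intertwining operator.}
The standard intertwining operator $\mathcal{M}(s)\colon I(s)\to\ol{I}(s)$ satisfies $\mathcal{M}(s)f_{s}=\alpha(s)\ol{f}_{s}$ for a rational function $\alpha$ of $q^{-2s}$.
Put $L(s)=L(s,\phi_{1}\otimes\phi_{2}^{\vee})$.
It has no pole for $\mathrm{Re}(s)\geq0$, because the rows of $b_{\phi_{X}}(\mfs)$ are distinct.
We claim that
\[
r(s):=\alpha(s)L(1+s)/L(s)
\]
is constant.

On the imaginary axis, $L(1+s)L(s)^{-1}\mathcal{M}(s)$ is a fixed positive multiple of a unitary operator (\cite{Sha}), and the norms of $f_{s,v}$ and $\ol{f}_{s,v}$ do not depend on $s$.
So $|r(s)|$ is a nonzero constant there.

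For $\mathrm{Re}(s)>0$, the operator $\mathcal{M}(s)$ is holomorphic and its image is the Langlands quotient of $I(s)$.
The multisegment of any other constituent is obtained by taking unions and intersections of linked segments, so its partitions are strictly larger than $b_{\phi_{X}}$.
By Proposition \ref{prop:mult}, such a constituent does not contain $\tilde{\lambda}$.
Hence $r(s)\neq0$.

Finally, we have $\alpha(s)\ol{\ell}(v)=\int_{\ol{U}}f_{s,v}(\ol{u})\,d\ol{u}$.
Suppose that $\ol{u}=xg$ with $x\in P$ and $g\in J$, and let $(x_{1},x_{2})$ be the Levi part of $x$.
Then $x_{2}^{-1}=e_{2}ge_{2}\in e_{2}\mfj e_{2}$, so $|\det x_{1}|=|\det x_{2}|^{-1}\leq1$.
Equality holds exactly when $e_{2}ge_{2}$ is a unit of $e_{2}\mfj e_{2}$, that is, when $\ol{u}=1+x_{2}e_{2}ge_{1}$ lies in $J$.
As $\mathrm{Re}(s)\to\infty$, the integral therefore tends to $\int_{J\cap\ol{U}}\ell(\tilde{\lambda}(\ol{u})v)\,d\ol{u}$.
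By Lemma \ref{lem:levi}, this is nonzero for some $v$.

So $r$, as a function of $q^{-2s}$, has no zero or pole in the closed unit disc, and has constant modulus on the circle.
The claim follows from the maximum principle.

\smallskip
\noindent\textit{Step 3: the Whittaker normalization.}
Now let $s\in\{0,s_{0}\}$, and write $\sim$ for equality up to a nonzero factor independent of $s$.
Fix an operator $A_{L}$ intertwining $(\Pi_{1}\boxtimes\Pi_{2})\circ\sigma$ with $\Pi_{1}\boxtimes\Pi_{2}$, and define $\mathcal{T}\colon\ol{I}(s)\to I(s)$ by $(\mathcal{T}f)(g)=A_{L}f(\sigma(g))$.
As $I(s)$ is irreducible, $\sigma$ acts on it by $t(s)\mathcal{T}\mathcal{M}(s)$ for a scalar $t(s)$.
The restrictions of $f_{s,v}$ and $\ol{f}_{s,v}$ to $J$ do not depend on $s$, so $\iota(s)\sim t(s)\alpha(s)$.

Let $\omega$ be a Whittaker functional of $\Pi_{1}\boxtimes\Pi_{2}$, and $\psi_{N}$ our generic character.
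The Whittaker functionals of $I(s)$ and $\ol{I}(s)$ are the Jacquet integrals
\[
W(f)=\int_{U'}\omega(f(wu))\psi_{N}(u)^{-1}du,\qquad\ol{W}(f)=\int_{U}\omega(f(u))\psi_{N}(u)^{-1}du,
\]
where $U'=\sigma_{0}(U)$ and $w$ is the block permutation matrix with $wU'w^{-1}=\ol{U}$.
By \cite{Sha}, we have $W\sim\gamma(s)\,\ol{W}\circ\mathcal{M}(s)$, where $\gamma(s)=\gamma(s,\phi_{1}\otimes\phi_{2}^{\vee},\psi_{E})$.

Write $\sigma=y\sigma_{0}$ with $y=D^{-1}D_{0}$.
Then $\sigma(wuy^{-1})=D^{-1}wD_{0}\cdot\sigma_{0}(u)$, and $wD_{0}$ is a unimodular element of $L$.
Substituting this into the integral and using the uniqueness of $\omega$, we get
\[
W(y^{-1}\cdot\mathcal{T}f)\sim|\det D_{1}|_{E}^{-s}\,\ol{W}(f).
\]
Since $\sigma_{0}=y^{-1}\sigma$ fixes $W$, it follows that $t(s)\sim|\det D_{1}|_{E}^{s}\gamma(s)$.
By Step 2,
\[
\iota(s)\sim|\det D_{1}|_{E}^{s}\cdot\varepsilon(s,\phi_{1}\otimes\phi_{2}^{\vee},\psi_{E})\cdot\frac{L(1-s,\phi_{1}^{\vee}\otimes\phi_{2})}{L(1+s,\phi_{1}\otimes\phi_{2}^{\vee})}.
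\]
The last quotient is $1$ at $s=0$ and at $s=s_{0}$, by conjugate self-duality.
As $\psi_{E}$ is unramified, the $\varepsilon$-factor is a constant times $q^{-2s\Art(\phi_{1}\otimes\phi_{2}^{\vee})}$.
Now \eqref{eq:disc} and \eqref{eq:ratio} give the result.
\end{proof}

\subsection{Main theorem}
Corollary \ref{cor:irr} and Propositions \ref{prop:main} and \ref{prop:label} together give the following.

\begin{thm}[Main theorem]\label{thm:main}
Let $E/F$ be an unramified quadratic extension of $p$-adic fields, where $p$ is any prime.
\begin{enumerate}
\item
Every irreducible supercuspidal representation of $\U(V^{\pm})$ is equivalent to $\pi_{X}=\cInd_{J^{\sigma}}^{\U(V_{X})}\lambda_{X}$ for a unique $X\in\SC(N)$ with $V_{X}\cong V^{\pm}$, and every $\pi_{X}$ is irreducible supercuspidal.
\item
The $L$-parameter of $\pi_{X}$ is $\phi_{X}$.
Thus its endoscopic lift via $\xi_{\pm1}$ is
\[
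\mathop{\times}_{\mfs,j}\St\bigl(\rho_{\mfs}^{\pm(-1)^{N-b_{j}(\mfs)}},b_{j}(\mfs)\bigr),
\]
where the parities are given by Proposition \ref{prop:parity}.
The representations $\pi_{X}$ and $\pi_{X'}$ have the same $L$-parameter if and only if $\{a_{0}(\mfs),a_{1}(\mfs)\}=\{a'_{0}(\mfs),a'_{1}(\mfs)\}$ for all $\mfs$.
\item
We have $\lan z_{\mfs,j},\pi_{X}\ran=(-1)^{\mu_{1,j}(\mfs)+\Art(\phi_{\mfs,j}\otimes\phi_{\mfs,j}'^{\vee})}$.
\end{enumerate}
\end{thm}

\begin{rem}
Let us recover the main theorem of \cite{Oi}.
Take $\sigma=\sigma_{0}$, a uniformizer $\varpi$ of $F$, a nontrivial character $\psi_{k}$ of $k$, and $b\in k_{E}^{\times}$ with $c(b)=(-1)^{N}b$.
On the standard pro-$p$ Iwahori subgroup $I^{+}$ of $\GL_{N}(E)$, put
\[
S(g)=\ol{g_{12}}+\cdots+\ol{g_{N-1,N}}+b\,\ol{g_{N1}\varpi^{-1}},\qquad\theta=\psi_{k}\circ\Tr_{k_{E}/k}\circ S.
\]
This is a $\sigma$-invariant simple character with $H^{1}=J^{1}=I^{+}$.
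For unitary $u$ we have $S(u)\in k$ and $\delta_{\zeta}(u)=1+a(u-1)$, where $a=\zeta/(\zeta-1)$ has trace $1$.
Hence $\theta^{\flat}=\psi_{k}\circ S$, which is the affine generic character of \cite{Oi}.
A character $\omega^{1}$ of $M^{\sigma}=\U_{1}(k)$ is the descent of $\omega(x)=\omega^{1}(x/c(x))$.
So the simple supercuspidal representation attached to $(\omega^{1},b)$ is $\pi_{X}$, where $X$ equals $(1,0)$ at one class and vanishes elsewhere.
Its $L$-packet for $\U_{N}(F)$ is a singleton, and its lifts are simple supercuspidal.

Lift $b$ to $\mcO_{E}^{\times}$ so that $c(b)=(-1)^{N}b$, and put $\varphi=\left(\begin{smallmatrix}0&I_{N-1}\\ \varpi b^{-1}&0\end{smallmatrix}\right)$.
Then $\varphi^{*}=-\varphi$, so we may take $y=\epsilon\varphi$ in Proposition \ref{prop:parity}.
The parity is $\boldsymbol{\lambda}(y)=\omega^{1}(-1)\boldsymbol{\lambda}(\varphi)$.
Therefore the lift via $\xi_{\pm1}$ has $\boldsymbol{\lambda}(\varphi)=\pm(-1)^{N-1}\omega^{1}(-1)$.
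This is the formula of \cite{Oi}, which thus holds for $p=2$ as well.
\end{rem}

\begin{thebibliography}{KMSW}
\bibitem[BHS]{BHS} C.~Blondel, G.~Henniart, and S.~Stevens, \emph{Jordan blocks of cuspidal representations of symplectic groups}, Algebra Number Theory \textbf{12} (2018).
\bibitem[BT]{BT} C.~Blondel and G.~K.-F.~Tam, \emph{Base change for ramified unitary groups: the strongly ramified case}, arXiv:2001.01316.
\bibitem[BHK]{BHK} C.~J.~Bushnell, G.~Henniart, and P.~C.~Kutzko, \emph{Local Rankin--Selberg convolutions for $\GL_{n}$: explicit conductor formula}, J. Amer. Math. Soc. \textbf{11} (1998).
\bibitem[BK93]{BK93} C.~J.~Bushnell and P.~C.~Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. \textbf{129}, 1993.
\bibitem[BK98]{BK98} C.~J.~Bushnell and P.~C.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998).
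\bibitem[Clo]{Clo} L.~Clozel, \emph{Characters of non-connected, reductive $p$-adic groups}, Canad. J. Math. \textbf{39} (1987).
\bibitem[Dat]{Dat} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu \textbf{8} (2009).
\bibitem[FS]{FS} J.~Fintzen and D.~Schwein, \emph{Construction of tame supercuspidal representations in arbitrary residue characteristic}, preprint, 2025.
\bibitem[HKSS]{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack, and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713; \emph{Cuspidal endo-support and strong beta extensions}, arXiv:2604.01781.
\bibitem[HO]{HO} G.~Henniart and M.~Oi, \emph{Simple supercuspidal $L$-packets of symplectic groups over dyadic fields}, preprint, 2022.
\bibitem[HL]{HL} R.~B.~Howlett and G.~I.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994).
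\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, and P.-J.~White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Kaw]{Kaw} N.~Kawanaka, \emph{On the irreducible characters of the finite unitary groups}, J. Math. Soc. Japan \textbf{29} (1977).
\bibitem[Kot]{Kot} R.~E.~Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. \textbf{60} (1986).
\bibitem[KSS]{KSS} R.~Kurinczuk, D.~Skodlerack, and S.~Stevens, \emph{Endo-parameters for $p$-adic classical groups}, Invent. Math. \textbf{223} (2021).
\bibitem[KS]{KS} R.~Kurinczuk and S.~Stevens, \emph{Cuspidal $\ell$-modular representations of $p$-adic classical groups}, J. Reine Angew. Math. \textbf{764} (2020).
\bibitem[LS]{LS} J.~Lust and S.~Stevens, \emph{On depth zero $L$-packets for classical groups}, Proc. London Math. Soc. \textbf{121} (2020).
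\bibitem[Lus]{Lus} G.~Lusztig, \emph{Irreducible representations of finite classical groups}, Invent. Math. \textbf{43} (1977).
\bibitem[Mie]{Mie} Y.~Mieda, \emph{Parity of the Langlands parameters of conjugate self-dual representations of $\GL(n)$ and the local Jacquet--Langlands correspondence}, arXiv:1603.04691.
\bibitem[MS]{MS} A.~M\'inguez and V.~S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $\GL_{n}$ sur un corps local non archim\'edien}, Proc. London Math. Soc. \textbf{109} (2014).
\bibitem[M{\oe}]{Moe} C.~M{\oe}glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. \textbf{233} (2007).
\bibitem[MR]{MR} C.~M{\oe}glin and D.~Renard, \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, in Lecture Notes in Math. \textbf{2221}, 2018.
\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015).
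\bibitem[Oi16]{Oi} M.~Oi, \emph{Endoscopic lifting of simple supercuspidal representations of unramified $\U_{N}$ to $\GL_{N}$}, arXiv:1603.08316.
\bibitem[Oi26]{Oi26} M.~Oi, \emph{Twisted endoscopic character relation for toral supercuspidal $L$-packets of classical groups}, arXiv:2603.15113.
\bibitem[SZ]{SZ} P.~Schneider and E.-W.~Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. \textbf{517} (1999).
\bibitem[S\'ec]{Sec} V.~S\'echerre, \emph{Supercuspidal representations of $\GL_{n}(F)$ distinguished by a Galois involution}, Algebra Number Theory \textbf{13} (2019).
\bibitem[Sha]{Sha} F.~Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $\GL(n)$}, Amer. J. Math. \textbf{106} (1984).
\bibitem[Sk]{Sk} D.~Skodlerack, \emph{Semisimple characters for inner forms I: $\GL_{m}(D)$}, Algebr. Represent. Theory \textbf{25} (2022).
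\bibitem[SS]{SS} D.~Skodlerack and S.~Stevens, \emph{Intertwining semisimple characters for $p$-adic classical groups}, Nagoya Math. J. \textbf{238} (2020).
\bibitem[St05]{St05} S.~Stevens, \emph{Semisimple characters for $p$-adic classical groups}, Duke Math. J. \textbf{127} (2005).
\bibitem[St08]{St08} S.~Stevens, \emph{The supercuspidal representations of $p$-adic classical groups}, Invent. Math. \textbf{172} (2008).
\bibitem[Tak]{Tak} Y.~Takaya, \emph{Characteristic-free approaches around Yu's construction}, arXiv:2605.03638.
\bibitem[Tam1]{Tam1} K.-F.~Tam, \emph{Endoscopic classification of very cuspidal representations of quasi-split unitary groups}, arXiv:1510.03963.
\bibitem[Tam2]{Tam2} G.~K.-F.~Tam, \emph{Endoscopic liftings of epipelagic representations for classical groups}, arXiv:2311.02812; \emph{Endoscopic liftings and parameters of epipelagic representations for classical groups}, arXiv:2609.28189.
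\bibitem[Wal]{Wal} J.-L.~Waldspurger, \emph{Les facteurs de transfert pour les groupes classiques: un formulaire}, Manuscripta Math. \textbf{133} (2010).
\bibitem[Zel]{Zel} A.~V.~Zelevinsky, \emph{Representations of finite classical groups: a Hopf algebra approach}, Lecture Notes in Math. \textbf{869}, 1981.
\end{thebibliography}

\end{document}
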